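\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}[section]

\begin{document}
\title{Antithetic multilevel coupling and the Koml\'os--Major--Tusn\'ady rate
for random walk approximations of SDEs with non-commutative coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In simulation and in tree methods, the Brownian increments of a stochastic
differential equation (SDE) are often replaced by simpler random vectors with the
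same mean and covariance. For constant coefficients, the theorems of
Koml\'os--Major--Tusn\'ady and Zaitsev couple the resulting $N$-step chain with the
solution so that the two paths are at distance $\OO(N^{-1/2}\log N)$. For
non-commutative diffusion coefficients the L\'evy areas prevent a direct transfer of
this bound, and the rates known to us have exponents below one half. We prove that
the rate $N^{-1/2}\log N$ holds nevertheless, in every dimension and every $L^p$,
for smooth coefficients with bounded derivatives and increments with an exponential
moment. No ellipticity is required. The rate is optimal, logarithm included, as soon
as the leading noise term of the first step is not Gaussian. It also holds in
probability for every non-explosive SDE with smooth coefficients. The proof takes
the antithetic swap from multilevel Monte Carlo and builds it into the coupling on
all dyadic levels. With the help of an auxiliary process, the area mismatch on each
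level then becomes a martingale. Applications to iterated sums and to random walks on
matrix groups and manifolds are given.
\end{abstract}

\section{Introduction}\label{sec:intro}

This paper is concerned with It\^o stochastic differential equations (SDEs)
\begin{equation}\label{eq:sde}
\dd X_t=\mu(X_t)\,\dd t+\sigma(X_t)\,\dd W_t,\quad t\in(0,T],\qquad X_0=x_0\in\R^d,
\end{equation}
where $W$ is an $m$-dimensional Brownian motion and $\sigma$ has columns
$\sigma_1,\dots,\sigma_m$. Let $h=T/N$ and $t_n=nh$. The simplified Euler scheme
\cite{KP} is
\begin{equation}\label{eq:euler}
Y_{n+1}=Y_n+\mu(Y_n)h+\sigma(Y_n)\sqrt h\,\xi_n,\qquad Y_0=x_0,
\end{equation}
where the $\xi_n$ are independent copies of a centered vector $\xi$ with identity
covariance, for instance a vector of random signs. Its piecewise linear interpolation
$\overline Y$ converges in law to $X$ \cite{SV}. The quantity that controls the
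error for all Lipschitz functionals of the path is the Wasserstein distance
\begin{equation}\label{eq:wass}
\mathcal W_p(\overline Y,X):=\inf\Big(\E\sup_{t\le T}|\overline Y_t-X_t|^p\Big)^{1/p},
\end{equation}
with the infimum taken over all couplings of the two laws.

For $\mu=0$ and $\sigma=\Id$, its order is classical. If $\xi$ has an exponential
moment, it is at most $N^{-1/2}\log N$. This was proved by Koml\'os, Major and
Tusn\'ady (KMT) \cite{KMT} for $m=1$ and, after work of Einmahl \cite{Einmahl}, by
Zaitsev \cite{Zaitsev} for all $m$. The order is optimal for non-Gaussian $\xi$
\cite{Bartfai,ER}. If the fields $\sigma_j$ commute, the solution is a locally
Lipschitz function of the driving path \cite{Doss,Sussmann}, which allows one to
transfer such bounds to SDEs.

Does the KMT rate survive without commutativity? The solution then depends on the
L\'evy areas of the driving path, and these are not continuous in the uniform norm.
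Rough path theory gives convergence \cite{BFH}, but the quantitative results we know
lose a power of $N$. Gelbrich \cite{Gelbrich} applied the KMT theorem on separate
blocks of steps, for schemes whose coefficients are frozen on the blocks, and
obtained exponents below $1/2$. Kifer \cite{Kifer1} treated \eqref{eq:euler} itself,
with a small exponent that depends on the dimension. Small exponents are also
available for dependent noise \cite{Kifer2,FK}. In one dimension, Skorokhod embedding
gives every exponent below $1/4$ for a related scheme, even with irregular
coefficients \cite{AKU}. The faster rates in \cite{AJK,CG,Davie,FL} concern schemes
with Gaussian increments, which is a different problem. To our knowledge, the order
of \eqref{eq:wass} has not been determined for non-commutative equations.

The same obstacle appears in multilevel Monte Carlo (MLMC). Giles and Szpruch
\cite{GS} overcame it by swapping the two halves of each Brownian increment, which
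changes the sign of the area error. Pang and Wang \cite{PW} extended this antithetic
method to superlinear coefficients. They modify the scheme in a step-dependent way
and introduce an auxiliary process, because the usual martingale arguments no longer
apply. We use these ideas to construct and analyze a coupling rather than an
estimator.

More precisely, we couple the walk $S_n=\sqrt h\sum_{k<n}\xi_k$ with $W$ so that the
KMT bound holds and the \emph{joint} law is unchanged when the two halves of any
dyadic block are swapped in both paths. Like other dyadic couplings, this one looks
into the future. Thus $W$ need not be a martingale in the joint filtration, and the
standard Gronwall argument for $Y_n-X_{t_n}$ is unavailable. We work instead with the
auxiliary process
\begin{equation}\label{eq:aux-intro}
U_n:=\Phi_{t_n}^{-1}(Y_n),
\end{equation}
where $\Phi$ is the stochastic flow of \eqref{eq:sde}. The main part of $U_n-x_0$ is a
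trapezoidal sum against the increments of $S-W$. We split this sum into dyadic
levels. On each block, its leading term changes sign when the block is reversed, and
is therefore a martingale difference. The $\OO(\log N)$ levels then contribute
$\OO(N^{-1/2}\log N)$ in total.

Our contributions are the following.
\begin{itemize}
\item We construct a swap-invariant coupling with the KMT rate in every dimension,
under an exponential moment only. The proof does not rely on the theorems of
\cite{KMT,Zaitsev}.
\item For a family of Milstein-type schemes that contains \eqref{eq:euler}, we prove
$\mathcal W_p(\overline Y,X)\le CN^{-1/2}\log N$ without commutativity or
ellipticity. One coupling serves all equations and all $p$. A matching lower bound
holds whenever $\sigma(x_0)\xi$ is not Gaussian.
\item We obtain the same rate in probability for smooth coefficients of arbitrary
growth, provided that the solution does not explode.
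\end{itemize}

Section \ref{sec:revisit} fixes notation and recalls the KMT theorem and the
antithetic swap. Section \ref{sec:main} presents the schemes, the coupling and the
main results. The driving paths are compared in Section \ref{sec:walk} and the
solutions in Section \ref{sec:error}. Section \ref{sec:examples} contains examples
and Section \ref{sec:conclusion} concludes. Several lemmas are proved in the
Appendix.

\section{The KMT approximation and the antithetic swap revisited}\label{sec:revisit}

We write $|\cdot|$ for the Euclidean norm of vectors and the Frobenius norm of
matrices, and $\|V\|_q=(\E|V|^q)^{1/q}$. Repeated indices $i,j\in\{1,\dots,m\}$ are
summed. For a smooth function $f$ on $\R^d$ put
\[
\LL^jf:=Df\,\sigma_j,\qquad \sigma_0:=\mu-\tfrac12\LL^j\sigma_j,\qquad
\LL^0f:=Df\,\sigma_0 .
\]
The positive constants $c,C$ may change from line to line. They may depend on the
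data and on a fixed exponent $p$, but never on $N$, on a level or on a block. We
often use Burkholder's inequality in the form
\begin{equation}\label{eq:burk}
\Big\|\max_n\Big|\sum_{k\le n}M_k\Big|\Big\|_p\le
C\Big(\sum_k\|M_k\|_p^2\Big)^{1/2},\qquad p\ge2,
\end{equation}
for martingale differences $M_k$.

A \emph{block of level} $\ell\ge0$ is a set $I=\{a,\dots,a+2^\ell-1\}$, where $a\ge0$
is a multiple of $2^\ell$. For $\ell\ge1$, its left and right halves are $I^-$ and
$I^+$. The Haar function of $I$ and the Haar coefficient of a sequence $z$ are
\[
\chi_I:=\one_{I^-}-\one_{I^+},\qquad z[I]:=\sum_k\chi_I(k)z_k .
\]

The result that we wish to extend is the following.

\begin{theorem}[\cite{KMT,Zaitsev}]\label{thm:kmt}
Let $\xi$ be centered, with identity covariance and an exponential moment. Then
independent copies $\xi_k$ of $\xi$ can be coupled with independent standard Gaussian
vectors $Z_k$ so that
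$\|\max_{n\le N}|\sum_{k<n}(\xi_k-Z_k)|\,\|_p\le C\log N$ for $p\ge1$ and $N\ge2$.
\end{theorem}

The logarithm is explained by the Erd\H os--R\'enyi law, which we need for the lower
bound.

\begin{theorem}[\cite{ER}]\label{thm:er}
Let $\zeta_k$ be i.i.d., real, centered and non-degenerate, and let
$\psi(t)=\log\E e^{t\zeta_0}$ be finite near $0$. Let $t>0$ lie in the interior of
$\{\psi<\infty\}$, and put $\iota=t\psi'(t)-\psi(t)$ and
$k_M=\lfloor\iota^{-1}\log M\rfloor$. Then, almost surely,
\[
\lim_{M\to\infty}\ \max_{0\le n\le M-k_M}\frac1{k_M}\sum_{k=n}^{n+k_M-1}\zeta_k=\psi'(t).
\]
\end{theorem}

A direct use of Theorem \ref{thm:kmt} loses half of the exponent for the L\'evy area.
Suppose that the rescaled paths are at distance $\delta$. Replacing them by polygons
of mesh $\Delta$ changes each area by order $\Delta^{1/2}$. Summation by parts bounds
the difference of the polygonal areas by order $\delta\Delta^{-1/2}$. The best choice
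of $\Delta$ gives only $\delta^{1/2}$.

This estimate ignores cancellation. A path with two successive increments $u,v$ has
area $\frac14(uv^{\top}-vu^{\top})$. Swapping $u$ and $v$ preserves the endpoint and
changes the sign of the area. In \cite{GS,PW}, the payoffs of the two paths are
averaged, and the level variance drops from $\OO(h)$ to $\OO(h^2)$. Here there is no
payoff to average. We make the swap a symmetry of the coupling, so that the
cancellation takes place between different blocks.

\section{Antithetic coupling in a non-commutative setting}\label{sec:main}

\subsection{Settings and a family of Milstein-type schemes}

Let $\Delta S_n=\sqrt h\,\xi_n$ and
$\Pi_n^{ij}=\frac12(\Delta S_n^i\Delta S_n^j-h\one_{i=j})$. We consider the schemes
\begin{equation}\label{eq:scheme}
Y_{n+1}=Y_n+\mu(Y_n)h+\sigma_j(Y_n)\Delta S_n^j+\theta_{ij}(Y_n)\Pi_n^{ij}
+r_h(Y_n,\xi_n),\qquad Y_0=x_0,
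\end{equation}
and denote their piecewise linear interpolation by $\overline Y$.

\begin{assumption}[Increments]\label{ass:xi}
The $\xi_n$ are independent copies of an $\R^m$-valued vector $\xi$ with $\E\xi=0$,
$\E\xi\xi^{\top}=\Id$ and $\E e^{\lambda|\xi|}<\infty$ for some $\lambda>0$.
\end{assumption}

\begin{assumption}[Coefficients]\label{ass:coef}
The maps $\mu,\sigma_0,\sigma_1,\dots,\sigma_m,\theta_{ij}:\R^d\to\R^d$ are smooth,
and each of their derivatives of order at least one is bounded.
\end{assumption}

\begin{assumption}[Remainder]\label{ass:rem}
The map $r_h$ is measurable, and for small $h$ it satisfies
$|r_h(y,z)|\le h^{3/2}(1+|y|)g_h(z)$, where $\limsup_{h\to0}\|g_h(\xi)\|_q<\infty$ for
every $q$.
\end{assumption}

Assumption \ref{ass:coef} covers coefficients in $C_b^\infty$ as well as affine
coefficients. The law of $\xi$ may be discrete or asymmetric, and its coordinates may
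be dependent.

\medskip\noindent\textbf{Example 1: Euler and truncated Milstein schemes.}
With $r_h=0$, the choice $\theta_{ij}=0$ gives \eqref{eq:euler}. The choice
$\theta_{ij}=\LL^i\sigma_j$ gives the Milstein scheme without L\'evy areas.

\medskip\noindent\textbf{Example 2: Tamed and projected schemes.}
Drive the tamed or projected Milstein schemes of \cite{PW} by $\Delta S_n$. On a fixed
ball, their coefficients are within $Ch$ of the original ones, and the projection is
the identity for small $h$. They therefore have the form \eqref{eq:scheme}, and
Assumption \ref{ass:rem} holds for $y$ in any ball.

\subsection{The antithetic multilevel coupling and main results}

The basic step couples a sum with random signs to a Gaussian vector by an odd map.

\begin{lemma}[Coupling on one block]\label{lem:one}
Let $u=(u_r)$ be a finite family in $\R^m$ with $\sum_ru_ru_r^{\top}=\Id$, and let
$\tau=(\sum_r|u_r|^4)^{1/2}$. Let $\varepsilon=(\varepsilon_r)$ be independent
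symmetric signs, and let $\eta\sim\mathcal N(0,\Id)$ be independent of $\varepsilon$.
There is a Borel map $\Gamma$ with
$\Gamma(u;-\varepsilon,-\eta)=-\Gamma(u;\varepsilon,\eta)$ such that
$\Gamma(u;\varepsilon,\eta)\sim\mathcal N(0,\Id)$ and
\[
\Big\|\sum_r\varepsilon_ru_r-\Gamma(u;\varepsilon,\eta)\Big\|_q\le Cq\tau
\qquad\text{for all }q\ge2,
\]
where $C$ depends only on $m$.
\end{lemma}

The proof is given in Appendix \ref{app:one}. Now let $N\ge2$, let $J$ be the least
integer with $2^J\ge N$, and put $L=2J$. We construct $2^L$ pairs $(\xi_k,Z_k)$ and
use only the first $2^J$. The surplus spares us a separate coupling of the total sums.
For $1\le\ell\le L$, define the level-dependent truncation
\begin{equation}\label{eq:trunc}
\nu_\ell:=2^\ell/L,\qquad \rho_\ell:=\nu_\ell^{1/16},\qquad
\mathscr P_\ell(x):=x\one_{\{|x|\le\rho_\ell\}},
\end{equation}
and let $\kappa=1+\E|\xi|^4$. The following inputs are independent:
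\begin{itemize}
\item a list of $2^L$ independent copies of $\xi$, and a vector $G_*\sim\mathcal N(0,\Id)$;
\item for each block $I\subset\{0,\dots,2^L-1\}$ of level $\ell\ge1$, independent
symmetric signs $\varepsilon_I=(\varepsilon_{I,r})_{0\le r<2^{\ell-1}}$ and a vector
$\eta_I\sim\mathcal N(0,\Id)$.
\end{itemize}

\noindent\textbf{Step I: halving.} The block of level $L$ receives the input list.
Suppose that $I$ has received $(y_0,\dots,y_{2^\ell-1})$. If $\varepsilon_{I,r}=1$,
then $y_{2r}$ becomes entry $r$ of the list of $I^-$, and $y_{2r+1}$ becomes entry $r$
of the list of $I^+$. If $\varepsilon_{I,r}=-1$, the two are exchanged. Finally,
$\xi_k$ is the only entry of the list of $\{k\}$.

\medskip\noindent\textbf{Step II: Gaussian coefficients.} With the list of $I$ as
above, set
\[
v_r=\mathscr P_\ell(y_{2r})-\mathscr P_\ell(y_{2r+1}),\qquad
Q_I=2^{-\ell}\sum_rv_rv_r^{\top},\qquad
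R_I=\sum_r\varepsilon_{I,r}v_r=(\mathscr P_\ell\xi)[I].
\]
We call $I$ \emph{regular} if
\begin{equation}\label{eq:regular}
\nu_\ell\ge1,\qquad |Q_I-\Id|\le\tfrac12,\qquad
\sum_{k<2^\ell}|\mathscr P_\ell(y_k)|^4\le\kappa2^\ell .
\end{equation}
For regular $I$, let $u_r=2^{-\ell/2}Q_I^{-1/2}v_r$ and
$G_I=\Gamma(u;\varepsilon_I,\eta_I)$. Otherwise let $G_I=\eta_I$.

\medskip\noindent\textbf{Step III: the Brownian motion.} Put
\begin{equation}\label{eq:Z}
Z_k=2^{-L/2}G_*+\sum_{\ell=1}^L\ \sum_{I\text{ of level }\ell}2^{-\ell/2}\chi_I(k)G_I,
\end{equation}
so that $Z[I]=2^{\ell/2}G_I$. Let $W_0=0$ and
$\Delta W_n=W_{t_{n+1}}-W_{t_n}=\sqrt h\,Z_n$. Between grid points, add independent
Brownian bridges to the linear interpolation.

\medskip
This coupling depends only on $N$, $T$ and the law of $\xi$. Theorem \ref{thm:walk}
shows that it has the correct marginals. We can now state the main results.

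\begin{theorem}[KMT rate for SDEs]\label{thm:main}
Let Assumptions \ref{ass:xi}--\ref{ass:rem} hold.
\begin{enumerate}
\item[(i)] Under the above coupling, for every $p\ge1$ there are $C$ and $N_0$ such that
\[
\Big\|\sup_{t\le T}|\overline Y_t-X_t|\Big\|_p\le C\,\frac{\log N}{\sqrt N},
\qquad N\ge N_0 .
\]
\item[(ii)] Suppose that $\sigma(x_0)\xi$ is not a (possibly degenerate) Gaussian
vector. Then there is $c>0$ such that, under any sequence of couplings,
\[
\lim_{N\to\infty}\PP\Big(\max_{n\le N}|Y_n-X_{t_n}|\ge c\,\frac{\log N}{\sqrt N}\Big)=1 .
\]
In this case $\mathcal W_p(\overline Y,X)$ has exact order $N^{-1/2}\log N$ for every
$p\ge1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Non-globally Lipschitz coefficients]\label{thm:local}
Let Assumption \ref{ass:xi} hold, let $\mu,\sigma_j,\theta_{ij}$ be smooth, and
suppose that \eqref{eq:sde} does not explode on $[0,T]$. Let Assumption \ref{ass:rem}
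hold for $y$ in each ball, with $g_h$ depending on the ball. Then, under the same
coupling,
\[
\lim_{A\to\infty}\limsup_{N\to\infty}
\PP\Big(\sup_{t\le T}|\overline Y_t-X_t|>A\,\frac{\log N}{\sqrt N}\Big)=0 .
\]
\end{theorem}

We first study the coupling itself and then pass to the solutions.

\section{Strong approximation of the driving random walk}\label{sec:walk}

Besides the bound of Theorem \ref{thm:kmt}, we need a symmetry and a bound on the
individual levels.

\begin{theorem}[Properties of the coupling]\label{thm:walk}
Let Assumption \ref{ass:xi} hold and let $p\ge1$.
\begin{enumerate}
\item[(i)] The $\xi_k$ are independent copies of $\xi$, and the $Z_k$ are independent
standard Gaussian vectors.
\item[(ii)] The law of $(\xi_k,Z_k)_{k<2^L}$ is invariant under swapping the halves of
any block, and under reversing the order within any block.
\item[(iii)] $\big\|\max_{n\le2^J}|\sum_{k<n}(\xi_k-Z_k)|\,\big\|_p\le CL$.
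\item[(iv)] $\sum_{\ell=1}^L\max_{I\text{ of level }\ell}\|(\xi-Z)[I]\|_p\le CL$.
\end{enumerate}
\end{theorem}

We estimate maxima through the norm $\|\cdot\|_L$, whose exponent is the number of
levels. Two elementary facts will be used repeatedly. First, for $V\ge0$,
\begin{equation}\label{eq:expmom}
\E e^{cV}\le e^{CL}\quad\Longrightarrow\quad\|V\|_{2L}\le C'L,
\end{equation}
because $\PP(V>CL/c+x)\le e^{-cx}$. Second, the $\nu_\ell$ form a geometric
progression with ratio $2$, so for fixed $a,c>0$,
\begin{equation}\label{eq:geom}
\sum_\ell\nu_\ell^{a}e^{-c\rho_\ell}\le C .
\end{equation}

Let $\mathcal G_\ell$ be generated by the input list, by $G_*$, and by the
$(\varepsilon_I,\eta_I)$ of all levels above $\ell$. The lists of level $\ell$ are
$\mathcal G_\ell$-measurable, and the $G_I$ of level $\ell$ are
$\mathcal G_{\ell-1}$-measurable. Let $\overline Q_\ell$ be the covariance matrix of
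$\mathscr P_\ell(\xi)$. Since $|Q_I^{1/2}-\Id|\le|Q_I-\Id|$, we have
\begin{equation}\label{eq:abc}
|R_I-Z[I]|\le\alpha_I+\beta_I+\gamma_I,
\end{equation}
where
\begin{align*}
\alpha_I&=\one_{\{I\text{ regular}\}}\,|R_I-2^{\ell/2}Q_I^{1/2}G_I|,\\
\beta_I&=\one_{\{I\text{ regular}\}}\,2^{\ell/2}|Q_I-\overline Q_\ell|\,|G_I|,\\
\gamma_I&=2^{\ell/2}|\overline Q_\ell-\Id|\,|G_I|
+\one_{\{I\text{ not regular}\}}\big(|R_I|+2^{\ell/2}|G_I|\big).
\end{align*}

\begin{lemma}[Level estimates]\label{lem:levels}
Let Assumption \ref{ass:xi} hold. For every block $I$ of level $\ell\ge1$,
\begin{equation}\label{eq:levels}
\E[e^{c\alpha_I}\mid\mathcal G_\ell]\le2,\qquad \|\beta_I\|_p\le C,\qquad
\|\gamma_I\|_L\le CL\nu_\ell^{1/2}e^{-c\rho_\ell}.
\end{equation}
For every chain $I_0\subset I_1\subset\dots\subset I_L$ of blocks of levels $0,\dots,L$,
\begin{equation}\label{eq:branch}
\Big\|\sum_{\ell=1}^L\beta_{I_\ell}\Big\|_L\le CL .
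\end{equation}
\end{lemma}

The proof, which uses only part (i) of Theorem \ref{thm:walk}, is in Appendix
\ref{app:levels}.

\begin{proof}[Proof of Theorem \ref{thm:walk}]
(i) The sequence $(\xi_k)$ is a permutation of the input list, and the permutation
depends only on the signs. Hence the $\xi_k$ are independent copies of $\xi$, even
conditionally on all signs. The same holds for the entries of each list. By Lemma
\ref{lem:one}, given $\mathcal G_\ell$, the $G_I$ of level $\ell$ are independent
standard Gaussian vectors. Descending through the levels shows that $G_*$ and all
$G_I$ are independent. Since \eqref{eq:Z} is an orthogonal transformation, the claim
on $(Z_k)$ follows.

(ii) Fix $I$ and replace $(\varepsilon_I,\eta_I)$ by $(-\varepsilon_I,-\eta_I)$. Also
exchange the inputs of each block contained in $I^-$ with those of its translate in
$I^+$. This preserves the law of the inputs. The lists of $I^-$ and $I^+$ are
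exchanged, and so is everything built from them. The list of $I$ is unchanged, so
$G_I$ changes sign. All other Gaussian coefficients are unchanged. The Haar functions
of larger blocks are constant on $I$. Thus the halves of $I$ are swapped in both
$(\xi_k)$ and $(Z_k)$. A reversal of $I$ is the composition of the swaps of all
blocks of positive level contained in $I$.

For (iii) and (iv) we may assume $L\ge p$, since this excludes only finitely many $L$.

(iii) Fix $1\le n\le2^J$. Let $f=\one_{\{0,\dots,n-1\}}$, let $f_\ell$ be its average
over the blocks of level $\ell$, and let $I_\ell$ be the block of level $\ell$ that
contains $n-1$. Then $f_{\ell-1}-f_\ell=c_\ell\chi_{I_\ell}$ with
$0\le c_\ell\le\frac12$. Therefore
\begin{equation}\label{eq:Dn}
\sum_{k<n}(\xi_k-Z_k)=\frac n{2^L}\sum_{k<2^L}(\xi_k-Z_k)
+\sum_{\ell=1}^Lc_\ell\big(R_{I_\ell}-Z[I_\ell]\big)+B,
\end{equation}
where $B$ collects the values removed by the truncations:
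\[
B=\sum_{k<2^L}\xi_k\sum_{\ell=1}^L\big(f_{\ell-1}(k)-f_\ell(k)\big)
\one_{\{|\xi_k|>\rho_\ell\}} .
\]
We show that each term in \eqref{eq:Dn} has $\|\cdot\|_L$-norm at most $CL$.

For the first term, $n2^{-L}\le2^{-L/2}$. The normalized sums $2^{-L/2}\sum\xi_k$ and
$2^{-L/2}\sum Z_k$ have an exponential moment bounded uniformly in $L$, so
\eqref{eq:expmom} applies.

For the second term we use \eqref{eq:abc}. Successive conditioning gives
$\E\exp(c\sum_\ell\alpha_{I_\ell})\le2^L$, and \eqref{eq:expmom} applies again. The
$\beta_{I_\ell}$ are handled by \eqref{eq:branch}, and the $\gamma_{I_\ell}$ by
\eqref{eq:levels} and \eqref{eq:geom}.

For $B$, let $\ell(k)=\min\{\ell\ge1:k\in I_\ell\}$. Because $\rho_\ell$ increases, the
inner sum in $B$ telescopes and has modulus at most one. It vanishes unless
$|\xi_k|>\rho_{\ell(k)}$. Hence
$|B|\le\sum_k|\xi_k|\one_{\{|\xi_k|>\rho_{\ell(k)}\}}$. At most $2^\ell=L\nu_\ell$
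indices have $\ell(k)=\ell$. By independence and \eqref{eq:geom},
\[
\E e^{\lambda|B|/2}\le\prod_k\big(1+Ce^{-\lambda\rho_{\ell(k)}/2}\big)
\le\exp\Big(CL\sum_\ell\nu_\ell e^{-\lambda\rho_\ell/2}\Big)\le e^{CL},
\]
and so $\|B\|_L\le CL$. Taking the maximum over $n\le2^J$ costs only the factor
$2^{J/L}=\sqrt2$ in the $\|\cdot\|_L$-norm.

(iv) We have
$\|\xi[I]-R_I\|_p\le2^\ell\|\xi\one_{\{|\xi|>\rho_\ell\}}\|_p\le CL\nu_\ell e^{-c\rho_\ell}$.
Together with \eqref{eq:abc} and \eqref{eq:levels}, this gives
\[
\|(\xi-Z)[I]\|_p\le C+CL\big(\nu_\ell+\nu_\ell^{1/2}\big)e^{-c\rho_\ell}.
\]
It remains to sum over $\ell$, using \eqref{eq:geom}.
\end{proof}

\section{Error analysis for the schemes}\label{sec:error}

Assumptions \ref{ass:xi}--\ref{ass:rem} are in force in all lemmas of this section.
For the upper bound we keep $h$ and continue both $Y$ and $X$ up to step $2^J$. Thus
we may assume that $N=2^J$ and $Nh\le2T$.

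For random variables, $V=\OO(a)$ means the following: for every $q\ge2$ there are
$C_q,h_q>0$ such that $\|V\|_q\le C_qa$ for $h\le h_q$, uniformly in all indices. By
H\"older's inequality, $\OO(a)\OO(b)=\OO(ab)$ regardless of dependence. We write
$S_{k,n}=S_n-S_k$, $W_{k,n}=W_{t_n}-W_{t_k}$ and $D_n=S_n-W_{t_n}$.

The first lemma concerns each marginal separately.

\begin{lemma}[Moment bounds]\label{lem:mom}
We have $\max_n|Y_n|+\sup_t|X_t|=\OO(1)$. For $k\le n$,
\[
\max_{k\le l\le n}|Y_l-Y_k-\sigma(Y_k)S_{k,l}|
+\sup_{t_k\le t\le t_n}|X_t-X_{t_k}-\sigma(X_{t_k})(W_t-W_{t_k})|=\OO(t_n-t_k).
\]
\end{lemma}

The proof is in Appendix \ref{app:mom}. We next recall standard facts on stochastic
flows \cite[Chapters 3 and 4]{Kunita}, \cite[Chapter V, \S2]{IW}. Under Assumption
\ref{ass:coef}, the solutions $\Phi_t(x)$ of \eqref{eq:sde} started at $x$ have a
version that is a flow of smooth diffeomorphisms. The inverse $\Psi_t=\Phi_t^{-1}$ is
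adapted to $W$ and satisfies
\begin{equation}\label{eq:transport}
\dd\Psi_t=\big(\tfrac12\LL^j\LL^j-\LL^0\big)\Psi_t\,\dd t-\LL^j\Psi_t\,\dd W_t^j .
\end{equation}
This equation may be differentiated in $x$. For every multi-index $\alpha$ and every $q$,
\begin{equation}\label{eq:flow}
\Big\|\sup_{t\le2T}|\partial^\alpha\Phi_t(x)|\Big\|_q
+\sup_{t\le2T}\|\partial^\alpha\Psi_t(x)\|_q\le C_{\alpha,q}(1+|x|).
\end{equation}
The bound for $\Psi_t$ follows from that for forward flows by time reversal, because
the reversed equation has coefficients $\mu-2\sigma_0$ and $-\sigma$. All stochastic
integrals are taken in the filtration of $W$ alone.

Along with the auxiliary process $U_n=\Psi_{t_n}(Y_n)$, we introduce
\[
F_n^j=(\LL^j\Psi_{t_n})(Y_n),\qquad H_n^{ij}=(\LL^i\LL^j\Psi_{t_n})(Y_n),\qquad
K_n^{ij}=\big(D\Psi_{t_n}\,(\theta_{ij}-\LL^i\sigma_j)\big)(Y_n),
\]
and the L\'evy areas
\[
A_n^{ij}=\frac12\int_{t_n}^{t_{n+1}}\Big((W^i_t-W^i_{t_n})\,\dd W^j_t
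-(W^j_t-W^j_{t_n})\,\dd W^i_t\Big).
\]

\begin{lemma}[Expansion of the auxiliary process]\label{lem:exp}
We have $F_n,H_n,K_n=\OO(1)$. For $k\le n$,
\begin{align}
K_n-K_k&=\OO\big((t_n-t_k)^{1/2}\big),\label{eq:K}\\
F_n^j-F_k^j&=H_k^{ij}S^i_{k,n}-H_k^{ji}W^i_{k,n}+\OO(t_n-t_k).\label{eq:F}
\end{align}
Moreover, with $\overline F_n=\frac12(F_n+F_{n+1})$ and $\Delta D_n=D_{n+1}-D_n$,
\begin{equation}\label{eq:U}
U_{n+1}-U_n=\overline F{}_n^j\Delta D_n^j+K_n^{ij}\Pi_n^{ij}+H_n^{ji}A_n^{ij}+\OO(h^{3/2}).
\end{equation}
\end{lemma}

The proof is in Appendix \ref{app:exp}. It is valid for any coupling. The symmetry
enters through the next lemma. Let $\mathcal H_n$ be the completed $\sigma$-field
generated by $(\xi_k)_{k<n}$ and $(W_t)_{t\le t_n}$. Then $F_n$, $H_n$ and $K_n$ are
$\mathcal H_n$-measurable. For a block $I=\{a,\dots,b-1\}$ of any level $\ell\ge0$, the
\emph{reversal} $\mathcal R_I$ is the map
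\[
\xi_k\mapsto\xi_{a+b-1-k}\quad(k\in I),\qquad
W_t\mapsto W_{t_a}+W_{t_b}-W_{t_a+t_b-t}\quad(t_a\le t\le t_b),
\]
which leaves all other values unchanged.

\begin{lemma}[Antithetic cancellation]\label{lem:anti}
If an integrable functional $M$ of $(\xi,W)$ satisfies $M\circ\mathcal R_I=-M$ almost
surely, then $\E[M\mid\mathcal H_a]=0$.
\end{lemma}

\begin{proof}
The map $\mathcal R_I$ reverses the order of the pairs $(\xi_k,Z_k)$, $k\in I$. It also
reverses the order of the corresponding bridges and replaces each bridge $w(\cdot)$ by
$-w(h-\cdot)$. The bridges are i.i.d., independent of the pairs, and invariant in law
under this replacement. By Theorem \ref{thm:walk}(ii), $\mathcal R_I$ preserves the
law of $(\xi,W)$. It fixes every bounded $\mathcal H_a$-measurable $V$. Hence
$\E[VM]=-\E[VM]$.
\end{proof}

We now sum the terms of \eqref{eq:U}, beginning with the two simpler ones.

\begin{lemma}\label{lem:easy}
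We have
\[
\max_{n\le N}\Big|\sum_{k<n}H_k^{ji}A_k^{ij}\Big|=\OO(\sqrt h),\qquad
\max_{n\le N}\Big|\sum_{k<n}K_k^{ij}\Pi_k^{ij}\Big|=\OO(\sqrt h\log N).
\]
\end{lemma}

\begin{proof}
Reversing the order of the increments of a polygon changes the sign of its area. The
area $A_k$ is the limit of the areas of the dyadic polygons inscribed in $W$, so it is
odd under $\mathcal R_{\{k\}}$. By Lemma \ref{lem:anti}, the terms of the first sum are
martingale differences. They are $\OO(h)$, and \eqref{eq:burk} gives the first claim.

For the second claim, let $k(\ell)=2^\ell\lfloor k/2^\ell\rfloor$. For $k<N$,
\[
K_k=K_0+\sum_{\ell=1}^J\big(K_{k(\ell-1)}-K_{k(\ell)}\big).
\]
The $\Pi_k$ are independent, centered and $\OO(h)$, so $K_0$ contributes
$\OO(\sqrt h)$. Consider a block $I$ of level $\ell$, and let $a$ and $a'$ be the first
elements of $I^-$ and $I^+$. The $\ell$-th difference is zero on $I^-$ and equals
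$K_{a'}-K_a$ on $I^+$. For every $n$, the contribution of $I$ is at most
\[
|K_{a'}-K_a|\max_{l\in I^+}\Big|\sum_{k=a'}^l\Pi_k\Big|
=\OO\big((2^\ell h)^{1/2}\big)\,\OO\big(2^{\ell/2}h\big).
\]
There are $N2^{-\ell}$ such blocks, so each of the $J$ levels contributes
$\OO(\sqrt h)$.
\end{proof}

The remaining sum carries the mismatch of the areas on all larger scales.

\begin{lemma}[Multilevel estimate]\label{lem:multi}
We have
$\max_{n\le N}\big|\sum_{k<n}\overline F{}_k^j\Delta D_k^j\big|=\OO(\sqrt h\log N)$.
\end{lemma}

\begin{proof}
Fix $p\ge2$. Put $\delta_I=\sqrt h\,(\xi-Z)[I]$, and let $b_\ell$ be the largest value
of $\|\delta_I\|_{2p}$ on level $\ell$. By Theorem \ref{thm:walk},
\begin{equation}\label{eq:input}
\Big\|\max_{n\le N}|D_n|\Big\|_{2p}+\sum_{\ell=1}^Jb_\ell\le C\sqrt h\log N .
\end{equation}
By \eqref{eq:F}, $F_n-F_k=\OO((t_n-t_k)^{1/2})$. Kolmogorov's chaining argument then
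gives, for a block $I=\{a,\dots,b-1\}$ of level $\ell$,
\begin{equation}\label{eq:osc}
\omega_I:=\max_{a\le k,n\le b}|F_n-F_k|=\OO\big((2^\ell h)^{1/2}\big),\qquad
\max_{n\le N}|F_n|=\OO(1).
\end{equation}
The Haar expansion on $\{0,\dots,N-1\}$ reads
\[
\Delta D_k=\frac{D_N}N+\sum_{\ell=1}^Je_{\ell,k},\qquad
e_{\ell,k}=2^{-\ell}\chi_I(k)\delta_I\quad\text{for $k$ in the block $I$ of level $\ell$}.
\]
Let $n(\ell)=2^\ell\lfloor n/2^\ell\rfloor$. The $e_{\ell,k}$ sum to zero over each block
of level $\ell$, and therefore
$\sum_\ell\sum_{n(\ell)\le k<n}e_{\ell,k}=D_n-\frac nND_N$. Consequently,
\begin{equation}\label{eq:split}
\begin{aligned}
\sum_{k<n}\overline F{}_k^j\Delta D_k^j
={}&\frac{D_N^j}N\sum_{k<n}\overline F{}_k^j+F_n^j\Big(D_n^j-\frac nND_N^j\Big)\\
&+\sum_{\ell=1}^J\underbrace{\sum_{n(\ell)\le k<n}
(\overline F{}_k^j-F_n^j)e_{\ell,k}^j}_{=:T_{1,\ell}(n)}
+\sum_{\ell=1}^J\underbrace{\sum_{k<n(\ell)}\overline F{}_k^je_{\ell,k}^j}_{=:T_{2,\ell}(n)} .
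\end{aligned}
\end{equation}
The first two terms are bounded by $3\max|F_n|\max|D_n|$, which has the required size.
By \eqref{eq:input}, it suffices to bound the maxima of $T_{1,\ell}$ and $T_{2,\ell}$ by
$Cb_\ell$ in $L^p$.

\medskip\noindent\textbf{Step I: the incomplete block.}
We have $|T_{1,\ell}(n)|\le\max_I\omega_I|\delta_I|$, where $I$ runs over the
$N2^{-\ell}$ blocks of level $\ell$. Since $p\ge2$, \eqref{eq:osc} yields
\[
\Big\|\max_n|T_{1,\ell}(n)|\Big\|_p\le C(N2^{-\ell})^{1/p}(2^\ell h)^{1/2}b_\ell\le Cb_\ell .
\]

\noindent\textbf{Step II: the complete blocks.}
For $I=\{a,\dots,b-1\}$ of level $\ell$, define
\[
\overline S_k=\tfrac12(S_{a,k}+S_{a,k+1}),\qquad
\Lambda_I(S)=2^{-\ell}\sum_{k\in I}\chi_I(k)\overline S_k,
\]
and define $\Lambda_I(W)$ in the same way. Both are $\OO((2^\ell h)^{1/2})$. Insert
\eqref{eq:F} with base point $a$. Because $\sum_k\chi_I(k)=0$, the term $F_a$ drops out:
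\begin{equation}\label{eq:block}
\sum_{k\in I}\overline F{}_k^je_{\ell,k}^j
=\underbrace{\big(H_a^{ij}\Lambda_I^i(S)-H_a^{ji}\Lambda_I^i(W)\big)\delta_I^j}_{=:M_I}
+\OO(2^\ell h)\,|\delta_I| .
\end{equation}
The $L^p$ norms of the remainders add up to at most $CNh\,b_\ell\le Cb_\ell$.

Let $k'=a+b-1-k$, so that $\chi_I(k')=-\chi_I(k)$. The reversal $\mathcal R_I$ sends
$\overline S_k$ to $S_{a,b}-\overline S_{k'}$. Hence it leaves $\Lambda_I(S)$ unchanged,
and likewise $\Lambda_I(W)$. It also leaves $H_a$ unchanged, and it sends $\delta_I$ to
$-\delta_I$. So $M_I$ is odd and $\mathcal H_b$-measurable. By Lemma \ref{lem:anti}, the
$M_I$ of level $\ell$, ordered from left to right, are martingale differences. By
\eqref{eq:burk}, the maximum of their partial sums has $L^p$ norm at most
\[
C(N2^{-\ell})^{1/2}(2^\ell h)^{1/2}b_\ell\le Cb_\ell .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
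(i) We have $U_0=x_0$. Summing \eqref{eq:U} and applying Lemmas \ref{lem:easy} and
\ref{lem:multi} gives
\[
U^*:=\max_{n\le N}|U_n-x_0|=\OO(\sqrt h\log N).
\]
By \eqref{eq:flow} and the Sobolev estimate \eqref{eq:sobolev} of the Appendix,
$\sup_t|D\Phi_t(x)|\le\Xi\,(1+|x|)^2$ for all $x$, where $\Xi=\OO(1)$. Since
$Y_n-X_{t_n}=\Phi_{t_n}(U_n)-\Phi_{t_n}(x_0)$,
\[
\max_n|Y_n-X_{t_n}|\le\Xi\,(1+|x_0|+U^*)^2\,U^*=\OO(\sqrt h\log N).
\]
Passing to $\sup_t|\overline Y_t-X_t|$ adds at most twice the largest oscillation of $X$
over one step. The maximum of $N$ variables of size $\OO(h)$ is $\OO(\sqrt h)$. By Lemma
\ref{lem:mom}, that oscillation is therefore at most a constant times
\[
\sup_t|\sigma(X_t)|\,\max_n\sup_{t_n\le t\le t_{n+1}}|W_t-W_{t_n}|+\OO(\sqrt h)
=\OO\big(\sqrt{h\log N}\big).
\]

(ii) Choose a unit vector $v$ for which $\zeta=\langle v,\sigma(x_0)\xi\rangle$ is not
Gaussian. Let $s^2>0$ be its variance and $\psi$ its cumulant generating function. We
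claim that $\psi'(t)^2\ne2s^2(t\psi'(t)-\psi(t))$ for some small $t>0$. Otherwise,
differentiating and using $\psi''>0$ would give $\psi'(t)=s^2t$ for all small $t>0$. By
analyticity, $\zeta$ would be Gaussian.

Fix such a $t$, let $M=\lfloor\sqrt N\rfloor$, and take $\iota$ and $k_M$ from Theorem
\ref{thm:er}. For a sequence $y$ put
\[
\Theta(y)=\frac1{k_M\sqrt h}\max_{0\le n\le M-k_M}\langle v,y_{n+k_M}-y_n\rangle .
\]
Since $t_M\le C\sqrt h$, Lemma \ref{lem:mom} shows that
\[
\max_{n\le M}|Y_n-x_0-\sigma(x_0)S_n|=\OO(\sqrt h),\qquad
\max_{n\le M}|X_{t_n}-x_0-\sigma(x_0)W_{t_n}|=\OO(\sqrt h).
\]
Apply Theorem \ref{thm:er} to $\zeta$ and to $\mathcal N(0,s^2)$, with the same $\iota$.
It follows that $\Theta(Y)\to\psi'(t)$ and $\Theta((X_{t_n})_n)\to s\sqrt{2\iota}$ in
probability. These statements involve only the marginal laws, and the two limits
differ. On the other hand, under any coupling,
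\[
\max_{n\le M}|Y_n-X_{t_n}|\ge\tfrac12k_M\sqrt h\,\big|\Theta(Y)-\Theta((X_{t_n})_n)\big| .
\]
Since $k_M\ge c\log N$ for large $N$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Multiply $\mu,\sigma_j,\theta_{ij}$ and $r_h$ by a smooth, compactly supported function
of $y$ that equals one for $|y|\le R+1$. The resulting processes $X^R,Y^R$ satisfy
Theorem \ref{thm:main}(i), and the coupling does not depend on $R$. If
$\sup_t|X_t|\le R$, then $X^R=X$. If, in addition,
$\sup_t|\overline Y{}^R_t-X^R_t|\le1$, then $Y^R$ stays in the ball of radius $R+1$, so
$Y^R=Y$. By Markov's inequality, the upper limit in the statement is at most
$\PP(\sup_t|X_t|>R)+C_R/A$. Let $A\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Examples}\label{sec:examples}

In all examples, $\xi$ satisfies Assumption \ref{ass:xi} and $N$ is large.

\medskip\noindent\textbf{Example 1: Path-dependent payoffs on trees.}
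Let $\xi$ take finitely many values, let $Y$ be given by \eqref{eq:euler}, and let
Assumption \ref{ass:coef} hold. Every functional $\phi$ that is $1$-Lipschitz for the
uniform norm satisfies
\[
|\E\phi(\overline Y)-\E\phi(X)|\le CN^{-1/2}\log N .
\]
This covers lookback and Asian payoffs on several assets. If $\sigma(x_0)\ne0$, then
$\sigma(x_0)\xi$ is not Gaussian. By Kantorovich duality, the supremum of the error
over these functionals then has exactly this order.

\medskip\noindent\textbf{Example 2: Iterated sums.}
Consider $\dd X=X\otimes\dd W$, $X_0=1$, in the tensor algebra of $\R^m$ truncated at
order $r$. This equation is linear. Its solution consists of the iterated It\^o
integrals of $W$, and \eqref{eq:euler} produces the iterated sums of the walk. Take
$T=1$ and $B_t=\sqrt N\,W_{t/N}$. Theorem \ref{thm:main} gives
\[
\Big\|\max_{n\le N}\Big|\sum_{k_1<\dots<k_r<n}\xi_{k_1}\otimes\dots\otimes\xi_{k_r}
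-\int_{0<s_1<\dots<s_r<n}\dd B_{s_1}\otimes\dots\otimes\dd B_{s_r}\Big|\Big\|_p
\le CN^{(r-1)/2}\log N,
\]
with one coupling for all $r$. The case $r=1$ is Theorem \ref{thm:kmt}, and the case
$r=2$ contains the L\'evy areas.

\medskip\noindent\textbf{Example 3: Random walks on matrix groups.}
Let $E_1,\dots,E_m$ be square matrices, and let $Y_{n+1}=Y_n\exp(E_j\Delta S_n^j)$ with
$Y_0=\Id$. This is \eqref{eq:scheme} with
\[
\sigma_j(y)=yE_j,\quad \mu(y)=\tfrac12yE_jE_j,\quad \theta_{ij}(y)=yE_iE_j,\quad
g_h(z)=C|z|^3e^{C\sqrt h|z|}.
\]
The walk can thus be coupled with the group-valued Brownian motion
$\dd X=XE_j\circ\dd W^j$ at rate $N^{-1/2}\log N$ in every $L^p$.

\medskip\noindent\textbf{Example 4: Geodesic random walks.}
Take a closed connected Riemannian manifold of dimension $m$, and embed its
orthonormal frame bundle in $\R^d$. Extend the standard horizontal fields to smooth,
compactly supported fields $\sigma_j$. Let $\xi$ be uniform on the sphere of radius
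$\sqrt m$, and obtain $Y_{n+1}$ from $Y_n$ by following the field $\sigma_j\Delta S_n^j$
for unit time. By Taylor's formula this is \eqref{eq:scheme} with
$\mu=\frac12\LL^j\sigma_j$ and $\theta_{ij}=\LL^i\sigma_j$. The projections of $Y$ and
$X$ are the geodesic random walk with step length $\sqrt{mh}$ and Brownian motion on
the manifold. Their largest distance at the grid times is $\OO(N^{-1/2}\log N)$.

\section{Conclusion and future research}\label{sec:conclusion}

We have determined the pathwise Wasserstein rate of random walk approximations of SDEs
with smooth non-commutative coefficients (Theorem \ref{thm:main}). It equals the KMT
rate of the driving walk. The L\'evy areas cause no further loss, because the coupling
can be made invariant under the antithetic swap on every level (Theorem
\ref{thm:walk}). The coupling is a tool of the proof, and we do not claim that it can
be sampled efficiently.

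Several questions are not settled here. For superlinear coefficients, Theorem
\ref{thm:local} gives the rate only in probability, and an $L^p$ bound under the
monotonicity conditions of \cite{PW} would need a substitute for the inverse flow. We
have not treated increments with only polynomial moments, nor tracked the dependence
on $d$ and $m$. Finally, the swap uses exchangeability, so the dependent noise of
\cite{Kifer2,FK} requires a further idea.

\appendix

\section{Proof of Lemma \ref{lem:one}}\label{app:one}

We transport along the Ornstein--Uhlenbeck interpolation and estimate the velocity.
This method is due to Otto and Villani \cite{OV}, and it was applied to normal
approximation in \cite{LNP,Bonis}. Constants in this proof depend only on $m$.

\medskip\noindent\textbf{Step I: construction.}
Let $V=\sum_r\varepsilon_ru_r$. By Khintchine's inequality,
$\|V\|_q+\|\eta\|_q\le C\sqrt q$. Put $t_*=\min(\tau,1)$. For $t\in[t_*,\pi/2]$, let
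\[
V_t=V\cos t+\eta\sin t,\qquad
b_t(x)=\E[\dot V_t\mid V_t=x]=x\cot t-\frac{\E[V\mid V_t=x]}{\sin t}.
\]
The law of $V_t$ is a symmetric finite Gaussian mixture. Hence $b_t$ is smooth and odd.
The derivative of $x\mapsto\E[V\mid V_t=x]$ is $\cos t/\sin^2t$ times the conditional
covariance of the bounded vector $V$. So $b_t$ is Lipschitz, uniformly in
$t\in[t_*,\pi/2]$.

Solve $\dot x_t=b_t(x_t)$ with $x_{t_*}=V_{t_*}$, and set
$\Gamma(u;\varepsilon,\eta)=x_{\pi/2}$. This map is Borel, and it is odd in
$(\varepsilon,\eta)$. For test functions $f$,
\[
\frac{\dd}{\dd t}\E f(V_t)=\E\langle\nabla f(V_t),b_t(V_t)\rangle .
\]
The continuity equation with a Lipschitz velocity has a unique solution
\cite[Section 8.1]{AGS}. Therefore $x_t$ has the law of $V_t$. In particular, $\Gamma$
is standard Gaussian, and
\begin{equation}\label{eq:A1}
\|V-\Gamma\|_q\le\|V-V_{t_*}\|_q+\int_{t_*}^{\pi/2}\|b_t(V_t)\|_q\,\dd t,\qquad
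\|V-V_{t_*}\|_q\le C\tau\sqrt q .
\end{equation}

\noindent\textbf{Step II: the velocity.}
Jensen's inequality gives $\|b_t(V_t)\|_q\le C\sqrt q$. For a second bound, put
$z_r=\langle u_r,\eta\rangle\cot t$ and $w_r=|u_r|^2\cot^2t$. Given $V_t$ and all signs
except $\varepsilon_r$, one observes $\varepsilon_ru_r\cos t+\eta\sin t$. Bayes' formula
yields
\[
\E[\varepsilon_r\mid V_t,(\varepsilon_{r'})_{r'\ne r}]=\tanh(z_r+\varepsilon_rw_r).
\]
Since $\sum_ru_ru_r^{\top}=\Id$, we also have $\eta\cos t=\sin t\sum_ru_rz_r$. Thus
\begin{equation}\label{eq:A2}
b_t(V_t)=\sin t\;\E\Big[\sum_ru_r\big(z_r-\tanh(z_r+\varepsilon_rw_r)\big)\Bigm|V_t\Big].
\end{equation}
Write $\tanh(z_r+\varepsilon_rw_r)=a_r^++\varepsilon_ra_r^-$, where
$a_r^\pm=\frac12(\tanh(z_r+w_r)\pm\tanh(z_r-w_r))$ depends on $\eta$ but not on the
signs. The bounds $|\tanh'|\le1$, $|\tanh''|\le1$ and $|z-\tanh z|\le|z|^3$ give
\[
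|a_r^-|\le w_r,\qquad |z_r-a_r^+|\le|z_r|^3+\min(w_r,w_r^2)\le|z_r|^3+w_r^{3/2}.
\]
As $\cot t\le1/t$, it follows that
\[
\Big\|\sum_ru_r(z_r-a_r^+)\Big\|_q\le Cq^{3/2}t^{-3}\sum_r|u_r|^4=Cq^{3/2}\tau^2t^{-3}.
\]
Khintchine's inequality, applied conditionally on $\eta$, and $\sum_r|u_r|^6\le\tau^3$
give
\[
\Big\|\sum_r\varepsilon_ru_ra_r^-\Big\|_q\le C\sqrt q\,\tau^{3/2}t^{-2}.
\]
By \eqref{eq:A2}, for $t\ge\tau$,
\[
\|b_t(V_t)\|_q\le C\big(q^{3/2}\tau^2t^{-2}+\sqrt q\,\tau\,t^{-1/2}\big).
\]
In \eqref{eq:A1}, use the first bound for $t\le\tau\sqrt q$ and this one for
$t>\tau\sqrt q$. Each part of the integral is at most $Cq\tau$. \qed

\section{Proof of Lemma \ref{lem:levels}}\label{app:levels}

\textbf{Step I: estimate of $\alpha_I$.}
If $I$ is regular, the eigenvalues of $Q_I$ lie in $[\frac12,\frac32]$ and
$\sum_r|v_r|^4\le8\kappa2^\ell$. Hence $\sum_r|u_r|^4\le32\kappa2^{-\ell}$ and
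$\alpha_I\le C2^{\ell/2}|\sum_r\varepsilon_{I,r}u_r-G_I|$. Lemma \ref{lem:one} gives
$\E[\alpha_I^q\mid\mathcal G_\ell]\le(Cq)^q$ for all $q\ge2$. This implies the first
bound in \eqref{eq:levels}.

\medskip\noindent\textbf{Step II: estimate of $\gamma_I$.}
The exponential moment of $\xi$ gives $|\overline Q_\ell-\Id|\le Ce^{-c\rho_\ell}$. By
Gaussian moment bounds and Khintchine's inequality,
\[
\|2^{\ell/2}G_I\|_{2L}\le C(2^\ell L)^{1/2}=CL\nu_\ell^{1/2},\qquad
\|R_I\|_{2L}\le CL\nu_\ell^{1/2}\rho_\ell .
\]
Choose $\nu_*\ge1$ such that $|\overline Q_\ell-\Id|\le\frac14$ whenever
$\nu_\ell\ge\nu_*$. The $v_r$ are i.i.d., $|v_r|\le2\rho_\ell$, and
$\E Q_I=\overline Q_\ell$. For $\nu_\ell\ge\nu_*$, Hoeffding's inequality applied to the
last two conditions in \eqref{eq:regular} gives
\[
\PP(I\text{ not regular})\le C\exp(-c2^\ell\rho_\ell^{-8})=C\exp(-cL\nu_\ell^{1/2}).
\]
Hence $\PP(I\text{ not regular})^{1/(2L)}\le C\exp(-c\nu_\ell^{1/2})$. After enlarging
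$C$, this also holds for $\nu_\ell<\nu_*$. H\"older's inequality now gives the third
bound in \eqref{eq:levels}.

\medskip\noindent\textbf{Step III: estimate of $\beta_I$.}
The matrix $2^{\ell/2}(Q_I-\overline Q_\ell)$ is a normalized sum of independent centered
matrices, whose moments are bounded uniformly in $\ell$ and $L$. By \eqref{eq:burk}, its
$L^{2p}$ norm is bounded. Thus $\|\beta_I\|_p\le C$.

\medskip\noindent\textbf{Step IV: proof of \eqref{eq:branch}.}
Only levels with $\nu_\ell\ge1$ contribute, and $\ell$ is restricted to these. Condition
on all signs. Then the $\xi_k$ are i.i.d., and the pairs formed in $I_\ell$ give a
deterministic bijection $\pi_\ell$ from $I_{\ell-1}$ to $I_\ell\setminus I_{\ell-1}$. Let
$y_{\ell,k}=\mathscr P_\ell(\xi_k)-\E\mathscr P_\ell(\xi)$, and let $\Omega_\ell$ be the
event $\sum_{k\in I_{\ell-1}}|\mathscr P_\ell(\xi_k)|^4\le\kappa2^\ell$. Define
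\begin{align*}
P_\ell&=2^{-\ell/2}\sum_{k\in I_\ell}\big(y_{\ell,k}y_{\ell,k}^{\top}-\overline Q_\ell\big),\\
P'_\ell&=\one_{\Omega_\ell}2^{-\ell/2}\sum_{k\in I_{\ell-1}}
\big(y_{\ell,k}y_{\ell,\pi_\ell(k)}^{\top}+y_{\ell,\pi_\ell(k)}y_{\ell,k}^{\top}\big).
\end{align*}
If $I_\ell$ is regular, then $\Omega_\ell$ occurs and
$2^{\ell/2}(Q_{I_\ell}-\overline Q_\ell)=P_\ell-P_\ell'$. Regard $P=(P_\ell)$ and
$P'=(P'_\ell)$ as vectors of dimension at most $m^2L$. By the Cauchy--Schwarz inequality,
\[
\sum_\ell\beta_{I_\ell}\le(|P|+|P'|)\Big(\sum_\ell|G_{I_\ell}|^2\Big)^{1/2}.
\]
The last factor is the norm of a standard Gaussian vector of dimension at most $mL$. Its
unconditional $\|\cdot\|_{2L}$-norm is at most $C\sqrt L$. It therefore suffices to prove
the same bound for $P$ and $P'$, uniformly in the signs.

Let $w=(w_\ell)$ be a unit vector. We claim that
\begin{equation}\label{eq:B1}
\E e^{\sqrt L\langle w,P\rangle}\le e^{CL},\qquad
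\E e^{\sqrt L\langle w,P'\rangle}\le e^{CL}.
\end{equation}
We use the inequality $\E e^g\le\exp(e^{C_0}\E g^2)$, valid for centered $g$ with
$|g|\le C_0$, together with
\begin{equation}\label{eq:B2}
\sum_\ell2^{-\ell/2}\rho_\ell^2=L^{-1/2}\sum_{\nu_\ell\ge1}\nu_\ell^{-3/8}\le CL^{-1/2}.
\end{equation}

Collect the terms of $\langle w,P\rangle$ that contain $\xi_k$ into one variable $g_k$.
The $g_k$ are independent and centered, and $|g_k|\le CL^{-1/2}$ by \eqref{eq:B2}. Group
the indices $k$ by the first level $a\ge1$ with $k\in I_a$. Young's convolution
inequality gives
\[
\sum_k\E g_k^2\le C\sum_{a=1}^L\Big(\sum_{\ell\ge a}2^{-(\ell-a)/2}|w_\ell|\Big)^2\le C .
\]
This proves the first bound in \eqref{eq:B1}.

Next, condition on $(\xi_k)_{k\in I_{\ell-1}}$. This determines $\Omega_\ell$ and all
$P'_a$ with $a<\ell$. Then $\langle w_\ell,P_\ell'\rangle$ is a sum of independent
centered terms bounded by $CL^{-1/2}$. Its conditional variance is at most
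\[
C|w_\ell|^2\,\one_{\Omega_\ell}2^{-\ell}\sum_{k\in I_{\ell-1}}|y_{\ell,k}|^2\le C|w_\ell|^2 .
\]
So the conditional expectation of $e^{\sqrt L\langle w_\ell,P_\ell'\rangle}$ is at most
$e^{CL|w_\ell|^2}$. Iterating over $\ell$ proves the second bound.

The unit sphere has a $\frac12$-net with at most $5^{m^2L}$ points, and
$|P|\le2\max_w\langle w,P\rangle$ over this net. Hence $\E e^{\sqrt L|P|/2}\le e^{CL}$,
and the same holds for $P'$. By \eqref{eq:expmom},
$\|P\|_{2L}+\|P'\|_{2L}\le C\sqrt L$. \qed

\section{Proof of lemmas in Section \ref{sec:error}}

\subsection{Proof of Lemma \ref{lem:mom}}\label{app:mom}

Work in the filtration of $(\xi_k)$ alone, and fix $q\ge2$. The terms of
\eqref{eq:scheme} that contain $\Delta S_n$ and $\Pi_n$ are martingale differences. Their
$L^q$ norms are at most $C\sqrt h(1+\|Y_n\|_q)$ and $Ch(1+\|Y_n\|_q)$, respectively. For
small $h$, the drift and the remainder have norm at most $Ch(1+\|Y_n\|_q)$, because
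$\xi_n$ is independent of $Y_n$. By \eqref{eq:burk},
\[
\Big\|\max_{l\le n}|Y_l|\Big\|_q^2\le C+Ch\sum_{l<n}\|Y_l\|_q^2 .
\]
Gronwall's inequality gives $\max_n|Y_n|=\OO(1)$. The same estimates then give
$Y_l-Y_k=\OO((t_l-t_k)^{1/2})$.

Now $Y_l-Y_k-\sigma(Y_k)S_{k,l}$ is the sum of the martingale
$\sum_{k\le r<l}(\sigma(Y_r)-\sigma(Y_k))\Delta S_r$ and of at most $n-k$ terms of size
$\OO(h)$. Since $\sigma$ is Lipschitz, \eqref{eq:burk} gives the claim for $Y$. The claim
for $X$ follows in the same way from the Burkholder--Davis--Gundy inequality in the
filtration of $W$. \qed

\subsection{Proof of Lemma \ref{lem:exp}}\label{app:exp}

Removing the noise by the inverse flow is a classical device \cite{Kunita}. The expansion
\eqref{eq:F} is of controlled path type, and such expansions were combined with Haar
series in \cite{GIP}. The point that needs care is that $Y_n$ and $\Psi$ are dependent.

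\medskip\noindent\textbf{Step I: substitution of random points.}
For a smooth random field $R$, write $R=\OO_*(a)$ if for every multi-index $\alpha$ there
is $b\ge0$ such that $\|\partial^\alpha R(x)\|_q\le C_{\alpha,q}\,a\,(1+|x|)^b$ for all
$q$ and $x$. This property is preserved by the operators $\LL^0,\dots,\LL^m$ and
$f\mapsto Df\,(\theta_{ij}-\LL^i\sigma_j)$.

Let $q>d$, and let $b$ be admissible for $|\alpha|\le1$. The Sobolev embedding on the unit
cubes $z+[0,1]^d$ gives
\begin{equation}\label{eq:sobolev}
\E\sup_x\frac{|R(x)|^q}{(1+|x|)^{(b+1)q}}
\le C\sum_{z\in\mathbb Z^d}\int_{z+[0,1]^d}
\frac{\E[|R(x)|^q+|DR(x)|^q]}{(1+|z|)^{(b+1)q}}\,\dd x\le Ca^q .
\end{equation}
The same argument applies when a supremum over $t$ is kept inside all expectations. By
\eqref{eq:sobolev} and H\"older's inequality, $R=\OO_*(a)$ and $V=\OO(1)$ imply
$\sup_{|x|\le|V|}|\partial^\alpha R(x)|=\OO(a)$, whatever the joint law of $R$ and $V$.
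We may therefore evaluate such fields at the points $Y_n$ and apply Taylor's formula
between these points.

\medskip\noindent\textbf{Step II: expansion in time.}
By \eqref{eq:flow}, $\Psi_t=\OO_*(1)$. For fixed $x$, apply the Burkholder--Davis--Gundy
inequality to \eqref{eq:transport} and to its derivatives. This gives
$\Psi_t-\Psi_s=\OO_*((t-s)^{1/2})$. Inserting this bound into \eqref{eq:transport} yields
\begin{equation}\label{eq:C1}
\Psi_t=\Psi_s-\LL^i\Psi_s\,(W_t^i-W_s^i)+\OO_*(t-s).
\end{equation}
Insert \eqref{eq:C1} once more, and use
\[
\int_{t_n}^{t_{n+1}}(W_t^i-W^i_{t_n})\,\dd W_t^j
=\tfrac12\big(\Delta W_n^i\Delta W_n^j-h\one_{i=j}\big)+A_n^{ij}.
\]
We obtain
\begin{equation}\label{eq:C2}
\Psi_{t_{n+1}}=\Psi_{t_n}-\LL^j\Psi_{t_n}\Delta W_n^j-h\LL^0\Psi_{t_n}
+\LL^j\LL^i\Psi_{t_n}\big(\tfrac12\Delta W_n^i\Delta W_n^j+A_n^{ij}\big)+\OO_*(h^{3/2}).
\end{equation}

\noindent\textbf{Step III: expansion in space.}
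Steps I and II and Lemma \ref{lem:mom} give $F_n,H_n,K_n=\OO(1)$ and \eqref{eq:K}. Apply
$\LL^j$ to \eqref{eq:C1} with $s=t_k$ and $t=t_n$, and evaluate the result at
$Y_n=Y_k+\sigma_i(Y_k)S^i_{k,n}+\OO(t_n-t_k)$. Taylor's formula gives \eqref{eq:F}.

For \eqref{eq:U}, note that
$D^2\Psi[\sigma_i,\sigma_j]=\LL^i\LL^j\Psi-D\Psi\,\LL^i\sigma_j$ and that
\[
\tfrac12\LL^i\sigma_j\,\Delta S_n^i\Delta S_n^j=\LL^i\sigma_j\,\Pi_n^{ij}+h(\mu-\sigma_0).
\]
By \eqref{eq:scheme} and Taylor's formula,
\begin{align*}
\Psi_{t_n}(Y_{n+1})&=U_n+F_n^j\Delta S_n^j+h(\LL^0\Psi_{t_n})(Y_n)
+\tfrac12H_n^{ij}\Delta S_n^i\Delta S_n^j+K_n^{ij}\Pi_n^{ij}+\OO(h^{3/2}),\\
(\LL^j\Psi_{t_n})(Y_{n+1})&=F_n^j+H_n^{ij}\Delta S_n^i+\OO(h).
\end{align*}
Now evaluate \eqref{eq:C2} at $Y_{n+1}$. In its terms of order $h$, replacing $Y_{n+1}$ by
$Y_n$ costs $\OO(h^{3/2})$. The terms containing $\LL^0$ cancel, and
\begin{align*}
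U_{n+1}-U_n={}&F_n^j\Delta D_n^j
+H_n^{ij}\big(\tfrac12\Delta S_n^i\Delta S_n^j-\Delta S_n^i\Delta W_n^j
+\tfrac12\Delta W_n^i\Delta W_n^j\big)\\
&+K_n^{ij}\Pi_n^{ij}+H_n^{ji}A_n^{ij}+\OO(h^{3/2}).
\end{align*}
The second term on the right equals
\[
\tfrac12\big(H_n^{ij}\Delta S_n^i-H_n^{ji}\Delta W_n^i\big)\big(\Delta S_n^j-\Delta W_n^j\big).
\]
By \eqref{eq:F}, this is $\frac12(F_{n+1}^j-F_n^j)\Delta D_n^j+\OO(h^{3/2})$, which proves
\eqref{eq:U}. \qed

\paragraph{Note on the sources of the coupling.}
The top-down dyadic construction in Section \ref{sec:main} goes back to \cite{KMT}.
Recursive random halving of a given collection of increments is used in
\cite{Chatterjee,BG}, and halving by assigning signs to pairs is used in \cite{DM}.
Dyadic couplings of L\'evy areas, for schemes with Gaussian increments, appear in
\cite{Davie,FL}. The bound in Theorem \ref{thm:walk}(iii) is that of \cite{KMT,Zaitsev};
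what is added here is that it holds together with properties (ii) and (iv).

\end{document}
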